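# Classification of convex ancient solutions of the Gauss curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all convex ancient solutions of the Gauss curvature flow in $\mathbb R^d$, with no assumption of symmetry, regularity or confinement. A noncompact solution is static or a translator. A compact solution sweeps out a product $\Omega\times\mathbb R^m$, where $\Omega$ is bounded and convex and $1\le m\le d$. Each such product is swept out by exactly one compact solution, up to translations in space and time.

## 1. Introduction

The Gauss curvature flow moves the boundary of a convex set $K_t\subset\mathbb R^d$ inward with speed equal to its Gauss curvature. A solution is *ancient* if it is defined for all sufficiently negative times. Its *swept region* is $D=\operatorname{int}\bigcup_tK_t$. Since flat sides can persist, we work with weak solutions (Section 2). These include all smooth complete convex solutions and the viscosity solutions of [An, CCD1].

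### Previous results

For $d=2$ the classification is due to Daskalopoulos–Hamilton–Šešum [DHS] and Bourni–Langford–Tinaglia [BLT]. For $d\ge3$, the best results known to me are the following.

- Urbas [Ur] classified the translators. There is one over each bounded convex domain of $\mathbb R^{d-1}$.
- K. Choi–Daskalopoulos and Brendle–K. Choi–Daskalopoulos showed that closed self-shrinkers are spheres; see [BCD].
- B. Choi–K. Choi–Daskalopoulos [CCD2] treated ancient solutions *assumed* to lie in a cylinder $\Omega\times\mathbb R$ with $\Omega$ bounded. The noncompact ones are translators. If $\partial\Omega$ is $C^{1,1}$, exactly one compact solution sweeps out the cylinder.
- B. Choi–K. Choi–Noh [CCN] constructed a rotationally symmetric "pancake" with flat sides in a slab of $\mathbb R^3$. So the cylinder assumption can fail.

### New results

**Theorem 1.** *Let $K_t$ be a convex ancient Gauss curvature flow in $\mathbb R^d$, $d\ge2$, extended to its maximal time interval.*

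*(a) If $K_t$ contains a line, the flow is static.*

*(b) If $K_t$ is unbounded and contains no line, the flow is one of Urbas' translators.*

*(c) If $K_t$ is compact, then after a rotation $D=\Omega\times\mathbb R^m$, where $1\le m\le d$ and $\Omega\subset\mathbb R^{d-m}$ is bounded, open and convex.*

*(d) Every such product is the swept region of a compact ancient flow. This flow is unique up to translations in time and along $\mathbb R^m$. After a translation it is $O(m)$-invariant.*

When $m=d$, the set $\Omega$ is a point, $|\Omega|=1$, and the flow is the shrinking sphere. Thus every other compact ancient flow lies in a slab.

The theorem removes both hypotheses of [CCD2]. It shows that the pancake of [CCN] is unique, without assuming symmetry. It also constructs all the remaining solutions.

**Corollary 2.** *A smooth complete convex ancient solution with positive Gauss curvature is a shrinking sphere, an Urbas translator, or the compact solution sweeping out a cylinder $\Omega\times\mathbb R$ with $\Omega$ bounded.*

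### Method

We start from the mechanism that B. Choi, K. Choi and Daskalopoulos [CCD1] used to prove forward convergence to translators. Chow's Harnack inequality turns information on position into information on speed. Then an integral quantity satisfies a differential inequality which it cannot sustain for infinite time once it is positive.

We apply this backward in time, to a *pair* of solutions. Their entropy is replaced by the deficit $\Delta$ in Minkowski's inequality between the two slices of volume $\tau$. We show that $\Delta$ is monotone and is $O(\tau)$, but grows faster than $\tau$ unless it vanishes.

Part (c) is an analogue of Wang's slab theorem for mean curvature flow [Wa], and it also uses an iteration over scales. Other borrowed ideas are credited where they occur.

## 2. Weak flows

Put $n=d-1$. We write $\sigma$ for the uniform probability measure on the unit sphere of the space under consideration. We rescale time so that the speed is the Gauss curvature divided by $|S^{n}|$.

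A *body* is a closed convex set with nonempty interior. For support functions $h_K$, area measures $S_K$, mixed volumes $V$ and curvature measures we refer to [Sc]. The notation $a\asymp b$ means $C^{-1}b\le a\le Cb$.

Let $\mathcal N(K)$ be the set of unit vectors in the polar of the recession cone of $K$. Almost every $\nu\in\mathcal N(K)$ is an outer normal at exactly one point $X_K(\nu)$. The Gauss curvature measure $\kappa_K$ is the image of $\sigma|_{\mathcal N(K)}$ under $X_K$. It is vaguely continuous under local Hausdorff convergence.

**Definition.** A *flow* is a continuous decreasing family of bodies $K_t$ such that
$$|E\cap(K_s\setminus K_t)|=\int_s^t\kappa_{K_r}(E)\,dr\qquad(s<t,\ E\text{ Borel}).\tag{2.1}$$

Equivalently, $X(r,\nu)=X_{K_r}(\nu)$ pushes $dr\,d\sigma$ forward to Lebesgue measure. This transport viewpoint is due to Bogachev and Kolesnikov [BK]. Smooth solutions are flows, and (2.1) passes to local limits whose slices are bodies.

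The recession cone is constant along a flow, because losing a recession direction would remove infinite volume. Hence
$$|K_s\setminus K_t|=(t-s)\,\sigma(\mathcal N(K_s)).\tag{2.2}$$

**Lemma 2.1.** *Let $K_t,K'_t$ be flows, with $K_t$ compact. Let $H$ be $\mathbb R^d$, or an open half-space with $K_t\cap\partial H=K'_t\cap\partial H$ for all $t$. Then $E(t)=|(K_t\setminus K_t')\cap H|$ is nonincreasing.*

*Proof.* Fix $a<b$. Let $W$ be the set of points of $H$ that belong to $K_t\setminus K'_t$ for some $t\in[a,b]$. On $W$ we have $1_{K_t\setminus K'_t}=1_{K_t}-1_{K'_t}$ for all $t$. Therefore
$$E(b)-E(a)=|W\cap(K'_a\setminus K'_b)|-|W\cap(K_a\setminus K_b)|.$$
By (2.1), it suffices to show for a.e. $(t,\nu)$ that $X'=X'(t,\nu)\in W$ implies $X=X(t,\nu)\in W$.

A point on two different boundaries of one flow lies on a boundary at a rational time. Such points form a null set, so we may assume $X'$ is not one of them. Since $X'\in W\cap K'_t$, it lies in $K_{t'}$ for some $t'>t$, and hence in $\operatorname{int}K_t$.

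It follows that $X\cdot\nu>X'\cdot\nu$. So the segment $(X',X]$ lies in $K_t\setminus K'_t$, which does not meet $\partial H$. Thus $X\in W$. ∎

**Lemma 2.2.** *Every body $K$ is the initial datum of a unique maximal flow, defined on $[0,|K|)$. The track $\{(z,t):z\in K_t\}$ of a maximal ancient flow is convex.*

*Proof.* Approximate $K$ from inside by smooth compact bodies $K^j$ of positive curvature. Their smooth flows exist until time $|K^j|$ [Ts, GH], and $|K^j_s\setminus K^j_t|=t-s$. By Blaschke's theorem and this equicontinuity, a subsequence converges to a flow on $[0,|K|)$. Any other flow from $K$ contains this one by Lemma 2.1, and equals it by (2.2).

Chow's Harnack inequality [Ch] states the following. For a smooth compact strictly convex flow starting at $t_0$, the speed at a fixed normal, multiplied by $(t-t_0)^{n/d}$, is nondecreasing. Equivalently, the track is convex in the variables $(z,(t-t_0)^{1/d})$. This property passes to the limit. Letting $t_0\to-\infty$, and normalizing the last variable affinely, gives convexity in $(z,t)$. ∎

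The viscosity solutions of [An, CCD1] are obtained by the same approximation, so they are flows.

## 3. Noncompact solutions

If $K_t$ contains a line, then $\sigma(\mathcal N(K_t))=0$, and (2.2) proves Theorem 1(a).

Suppose $K_t$ is unbounded and contains no line. Then $c=\sigma(\mathcal N(K_t))>0$, and the flow exists for all $t\in\mathbb R$. Rotate so that $e_d$ is a recession direction.

The projection $\Omega\subset\mathbb R^n$ of $\operatorname{int}K_t$ is independent of $t$, since otherwise infinite volume would be lost. Over $\Omega$, the set $K_t$ is the epigraph of a finite function $u(\cdot,t)$. By Lemma 2.2, $u$ is convex on $\Omega\times\mathbb R$. By (2.2),
$$\int_\Omega\big(u(y,t)-u(y,s)\big)\,dy=c\,(t-s).\tag{3.1}$$

The recession function of a convex function does not depend on the base point. So $\lambda=\lim_{t\to\infty}u(y,t)/t\in[0,\infty]$ is independent of $y$, and
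$$u(y,t)-u(y,s)\le\lambda(t-s)\qquad(s<t).\tag{3.2}$$
In particular $\lambda>0$. Monotone convergence of the difference quotients in (3.1) gives $\lambda|\Omega|=c$. Hence $\lambda<\infty$ and $\Omega$ is bounded. Now (3.1) forces equality in (3.2), so $u(y,t)=u_0(y)+\lambda t$.

By (2.1), $\det D^2u_0=\lambda|S^n|(1+|Du_0|^2)^{d/2}$ in the Alexandrov sense. Since $\Omega$ is bounded, $c=\frac12$, so $\partial u_0(\Omega)$ has full measure in $\mathbb R^n$. By [Ur], on each bounded convex $\Omega$ there is exactly one convex function with these two properties, up to an additive constant. This proves Theorem 1(b).

## 4. Blow-downs of compact solutions

From now on flows are compact, and we index them by the time $\tau$ remaining until extinction. Thus $K_\tau$ increases and $|K_\tau|=\tau$.

Fix an ancient flow and choose the origin in $\bigcap_\tau K_\tau$. By Lemma 2.2, the function $T(z)=\inf\{\tau:z\in K_\tau\}$ is convex, and $h(\nu,\tau)=h_{K_\tau}(\nu)$ is concave in $\tau$. We write $\dot h$ for the right derivative in $\tau$. Since $T(0)=0$,
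$$K_\tau\subset K_{\lambda\tau}\subset\lambda K_\tau\qquad(\lambda\ge1).\tag{4.1}$$
By (2.1), the map $(T,\nabla T/|\nabla T|)$ pushes Lebesgue measure on $D$ to $d\tau\,d\sigma$.

**Lemma 4.1.** *Let $U:\mathbb R^p\to[0,\infty]$ be convex with minimum $0$. Suppose its sublevel sets $P_s$, $s>0$, are compact bodies, with support functions $h(\cdot,s)$. Let $g$ be positive and continuous on $\Gamma=\operatorname{int}\{U<\infty\}$, and suppose that $(U,\nabla U/|\nabla U|)$ pushes $g\,dx$ to $ds\,d\sigma$.*

*Let $S^g_s$ be the image of $g\,\mathcal H^{p-1}|_{\partial P_s\cap\Gamma}$ under the Gauss map. Then $\dot h\,dS^g_s=d\sigma$ for a.e. $s$. If $g$ is constant, $S^g_s$ may be replaced by $gS_{P_s}$.*

*Proof.* Suppose $U$ is differentiable at $x\in\partial P_s\cap\Gamma$, and let $\nu$ be the normal there. The tangent plane inequality gives $\dot h(\nu,s)\le1/|\nabla U(x)|$. Moving from $x$ in the direction $\nu$ gives the reverse inequality. The first claim now follows from the coarea formula.

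If $P_s$ has a unique normal $\nu$ at a point of $\partial\Gamma$, then $\nu$ supports $\Gamma$ there, so $\dot h(\nu,s)=0$. This gives the second claim. ∎

In particular, for our flow,
$$\dot h\,dS_{K_\tau}=d\sigma\qquad\text{for a.e. }\tau.\tag{4.2}$$

Let $a_1(\tau)\le\dots\le a_d(\tau)$ be the semiaxes of the John ellipsoid of $K_\tau-K_\tau$, and put $a_0=0$. Let $r(\tau)=\max_{K_\tau}|z|$, so that $r\asymp a_d$. By (4.1),
$$C^{-1}a_j(\tau)\le a_j(\lambda\tau)\le C\lambda\,a_j(\tau)\qquad(\lambda\ge1).\tag{4.3}$$

Let $m\ge1$ be the largest integer with $\inf_{\tau\ge1}a_{d-m+1}/r>0$. Put $k=d-m$ and $\chi=a_k/r$. Then $\liminf_{\tau\to\infty}\chi=0$, and
$$a_1\cdots a_k\,r^m\asymp\tau\qquad(\tau\ge1).\tag{4.4}$$

Call a sequence $\tau_i\to\infty$ *admissible* if $\chi(\tau_i)\to0$. Let $\mathcal P$ be the set of all families
$$P_s=\lim_iK_{s\tau_i}/r(\tau_i),\qquad s>0,$$
obtained along admissible sequences. By (4.1), every admissible sequence has a subsequence along which this limit exists, locally uniformly in $s$. A diagonal argument shows that $\mathcal P$ is compact. By (4.3), it is invariant under the rescalings
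$$(P_s)\mapsto(P_{\lambda s}/\varrho_\lambda),\qquad\varrho_\lambda=\max_{P_\lambda}|x|,\quad\lambda>0.\tag{4.5}$$
Each family lies in an $m$-dimensional subspace, which we identify with $\mathbb R^m$. We write $B_\varrho$ for the closed ball of radius $\varrho$ about $0$ in $\mathbb R^m$.

**Proposition 4.2.** *Every member of $\mathcal P$ is $P_s=B_{s^{1/m}}$.*

The proof occupies the rest of this section.

### 4.1 The limit is a weighted flow

**Lemma 4.3.** *Let $(P_s)\in\mathcal P$ and $\Gamma=\operatorname{int}\bigcup P_s\subset\mathbb R^m$.*

*(i) The hypotheses of Lemma 4.1 hold with a weight $g$ such that $g^{1/d}$ is concave.*

*(ii) $\Gamma$ is unbounded, and $P_s\to\{0\}$ as $s\to0$.*

*(iii) Let $e$ be a unit recession direction of $\Gamma$, and let $\iota$ be the reflection in $\{x\cdot e=\lambda\}$. If the inclusion $\iota(P_s\cap\{x\cdot e<\lambda\})\subset P_s$ holds for $s=s_0$, then it holds for all $s<s_0$.*

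*Proof.* (i) Write $z=(y,x)\in\mathbb R^k\times\mathbb R^m$ and $\pi z=x$. Let
$$M_i=O_i\operatorname{diag}(a_1,\dots,a_k,r,\dots,r),$$
evaluated at $\tau_i$, where the orthogonal map $O_i$ takes the coordinate axes to the axes of the John ellipsoid. The bodies $M_i^{-1}K_{\tau_i}$ are uniformly bounded, and their volumes are bounded below. By (4.1), along a subsequence $M_i^{-1}K_{s\tau_i}\to\hat K_s$ for all $s>0$. Here $|\hat K_s|=cs$ with $c>0$, and $\pi\hat K_s=P_s$.

Let $\hat T$ be the convex function with sublevel sets $\hat K_s$, and let $\hat D=\operatorname{int}\{\hat T<\infty\}$. The functions $T_i=T\circ M_i/\tau_i$ converge to $\hat T$ on $\hat D$, and to $\infty$ outside its closure. By convexity their gradients converge a.e. on $\hat D$.

The map $(T_i,\nabla T_i/|\nabla T_i|)$ pushes Lebesgue measure to $c_i\,ds\,d\mu_i$. Here $c_i\to c$, and $\mu_i$ is the image of $\sigma$ under $\nu\mapsto M_i^{\top}\nu/|M_i^\top\nu|$. Since $\chi(\tau_i)\to0$, the measures $\mu_i$ converge to the uniform measure on $\{0\}\times S^{m-1}$. Dominated convergence gives the corresponding identity for $\hat T$. In particular $\nabla_y\hat T=0$ a.e.

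Hence on $\hat D$ we have $\hat T(y,x)=U(x)$, where $U(x)=\min_{y'}\hat T(y',x)$. The fibres of $\hat D$ over $\Gamma=\pi\hat D$ are therefore bounded. Let $g(x)$ be $1/c$ times the volume of the fibre over $x$. The transport property follows from Fubini's theorem, and the concavity from the Brunn–Minkowski inequality.

(ii) We have $\int_{P_s}g=s$, and $g$ is bounded on bounded sets. So $\Gamma$ is unbounded. The same identity shows that the inradius of $P_s$ tends to $0$ as $s\to0$. By the definition of $m$, the diameter of $P_s$ is at most a fixed multiple of its inradius.

(iii) Take points of $\hat D$ lying over $x_0+je$, with $x_0\in\Gamma$ and $j\to\infty$. A limit of their directions is a recession direction of $\hat D$. Its projection is nonzero because the fibres are bounded. So $\hat D$ has a recession direction $v$ with $\pi v=e$.

Apply Lemma 2.1 to the original flow and its mirror image in the hyperplane
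$$\{w:\ w\cdot M_iv/|M_iv|=\lambda r(\tau_i)\}.$$
In the coordinates $z=M_i^{-1}w$, these hyperplanes converge to $\{x\cdot e=\lambda\}$. The reflections converge to $\hat\iota z=z+2(\lambda-x\cdot e)v$. Hence
$$E(s)=|(\hat K_s\setminus\hat\iota\hat K_s)\cap\{x\cdot e<\lambda\}|$$
is nondecreasing in $s$.

If $z\in\operatorname{int}\hat K_{s_0}$ and $x\cdot e<\lambda$, then $\hat\iota z\in\hat D$ and $\pi\hat\iota z=\iota x\in P_{s_0}$. So $\hat\iota z\in\hat K_{s_0}$. Thus $E(s_0)=0$, and $E(s)=0$ for $s<s_0$. Taking closures and projecting gives (iii). ∎

### 4.2 The limit is entire

The next lemma is Caffarelli's strict convexity argument [Ca], with a concave weight. See [FJ] for general doubling measures.

**Lemma 4.4.** *Suppose $\Gamma$ is a cone with apex $0$, and $\dot h\,dS_s^g=d\sigma$ for a given $s$. Let $\nu$ be a unit normal of $P_s$ at a point $x$, with $\nu\cdot v>0$ for some $v\in\Gamma$. Then $\nu$ is the only unit normal at $x$.*

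*Proof.* This is trivial for $m=1$. Otherwise take $v=e_m$. Let $\Pi\subset\mathbb R^{m-1}$ be the projection of $P_s$, and let $u$ be the concave function describing its upper boundary. Since $g^{1/d}$ is positive and concave, $g$ is nondecreasing in the recession direction $v$. Hence $G(x')=g(x',u(x'))$ is positive on $\operatorname{int}\Pi$, and $G^{1/d}$ is concave.

Put $f(p)=h_{P_s}(p,1)$ for $p\in\mathbb R^{m-1}$. It suffices to show that $f$ is strictly convex.

On the open hemisphere $\{\nu\cdot v>0\}$ we have $h(\nu,s')\to\infty$ locally uniformly as $s'\to\infty$. By concavity, $\dot h(\cdot,s)$ is locally bounded between positive constants there. Projecting the identity $\dot h\,dS^g_s=d\sigma$ onto $\Pi$ gives
$$\int_{\partial f(E)}G\asymp|E|\qquad\text{for Borel }E\text{ in any fixed bounded set}.\tag{4.6}$$

Suppose $f$ is not strictly convex. Subtracting an affine function, which translates $\Pi$, we may assume that $f\ge0$ and that $Z=\{f=0\}$ has more than one point. As $\Pi$ has interior points, $Z$ contains no line, so it has an exposed point. Choose coordinates with $0\in Z$ and $Z\setminus\{0\}\subset\{p_1<0\}$. Fix a point of $Z$ with $p_1=-b<0$.

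Let $f_\epsilon=f-\epsilon(p_1+2b)$ and $W=\{f_\epsilon\le0\}$. As $\epsilon\downarrow0$, these convex sets decrease to the compact set $Z\cap\{p_1\ge-2b\}$. So for small $\epsilon$ they are uniformly bounded, and $\delta=\max_Wp_1\to0$. Also $f_\epsilon(0)=-2b\epsilon$, and $f_\epsilon\ge-3b\epsilon$ on $W$.

Put $\xi=\epsilon e_1$ and $Q=(W-W)^\circ\subset W^\circ$. By John's theorem $W\supset p_0+2c(W-W)$ for some $p_0$ and some $c=c(m)>0$. Put $W'=p_0+c(W-W)$. Convexity gives
$$\xi+2b\epsilon W^\circ\subset\partial f(W)\subset\Pi,\qquad\partial f(W')\subset\xi+(3b\epsilon/c)\,Q.$$
By concavity of $G^{1/d}$, we have $G\ge2^{-d}G(\xi)$ on $\xi+b\epsilon W^\circ$. Since $Q$ is symmetric and $\xi+2b\epsilon Q\subset\Pi$, concavity also gives $G\le CG(\xi)$ a.e. on $\partial f(W')$. As $|W|\le C|W'|$, (4.6) yields $|W^\circ|\le C|Q|$, with $C$ independent of $\epsilon$.

On the other hand, $W^\circ$ contains $Q$ and the point $e_1/\delta$, whose $Q$-norm is at least $b/\delta$. So $W^\circ$ contains at least $b/(2\delta)$ nonoverlapping translates of $Q/2$. This is a contradiction for small $\epsilon$. ∎

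**Lemma 4.5.** *For every member of $\mathcal P$, $\Gamma=\mathbb R^m$.*

*Proof.* The quantity $|\Gamma\cap B_1|=\sup_s|P_s\cap B_1|$ is lower semicontinuous on $\mathcal P$, so it has a minimizer. By (4.5) and $\varrho_\lambda\to\infty$, it suffices to show that $\Gamma=\mathbb R^m$ for this minimizer.

For $\lambda\geq1$ we have $\Gamma/\varrho_\lambda\subset\Gamma$, and minimality forces these two sets to agree in the open unit ball. Hence $\Gamma$ is a cone with apex $0$.

Suppose $\Gamma\ne\mathbb R^m$. Then $\Gamma$ meets its dual cone. Otherwise a vector $w\neq0$ separating them would lie in the dual cone and satisfy $w\cdot w\le0$. So there is a unit vector $e\in\Gamma$ with $\Gamma\subset\{x\cdot e>0\}$.

Fix $s_0$ as in Lemma 4.4, and consider the chords of $P_{s_0}$ parallel to $e$. We claim that their upper endpoints satisfy $x\cdot e\ge2\lambda$ for some $\lambda>0$. Each upper endpoint has a unit normal with $\nu\cdot e\ge0$. If the claim fails, a limit point has $x\cdot e=0$, and has both such a normal $\nu$ and the normal $-e$. This contradicts Lemma 4.4, applied with $v=e+\epsilon\nu\in\Gamma$.

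The lower endpoints satisfy $x\cdot e\ge0$. So the hypothesis of Lemma 4.3(iii) holds, and $2\lambda e=\iota(0)\in P_s$ for all $s<s_0$. This contradicts Lemma 4.3(ii). ∎

Guan and Ni [GN] use reflection for a related purpose, to keep their entropy point away from the boundary.

### 4.3 Proof of Proposition 4.2

A positive concave function on $\mathbb R^m$ is constant, so $g$ is constant. The function $U$ is continuous with $U(0)=0$, so the support functions $h$ of $P_s$ are positive. Since $\Gamma=\mathbb R^m$, also $\dot h>0$. Lemma 4.1 gives, for a.e. $s$,
$$\int\frac h{\dot h}\,d\sigma=gm|P_s|=ms.$$

Consider Firey's entropy [Fi],
$$\mathcal E(P)=\int\log h_P\,d\sigma-\tfrac1m\log|P|.$$
By Cauchy–Schwarz,
$$\frac d{ds}\mathcal E(P_s)=\int\frac{\dot h}h\,d\sigma-\frac1{ms}\ge0.$$
Equality implies that $h\,dS_{P_s}$ is a multiple of $\sigma$. In that case Caffarelli's regularity theory for the Minkowski problem [Ca] shows that $\partial P_s$ is smooth and strictly convex. A closed, smooth, strictly convex hypersurface whose Gauss curvature is proportional to its support function is a sphere centred at $0$. This is [BCD] for $m\ge3$ and [AL] for $m=2$, and the case $m=1$ is immediate. So $P_s$ is a centred ball on any interval where $\mathcal E(P_s)$ is constant.

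The function $\mathcal E(P_1)$ is continuous on the compact set $\mathcal P$, and $\mathcal E$ is scale invariant. At a maximizer, (4.5) shows that $\mathcal E(P_s)$ is constant for $s\ge1$. At a minimizer it is constant for $s\le1$. Both extreme values therefore equal $\mathcal E(B_1)$.

So $\mathcal E(P_s)$ is constant for every member of $\mathcal P$, and all $P_s$ are centred balls. The radii are determined by $\varrho_1=1$ and $|P_s|=s/g$. ∎

## 5. The swept region

We use two elementary facts. First, if $\nu_L$ is the projection of $\nu$ to an $m$-dimensional subspace $L$, then
$$\sigma\{|\nu_L|\le\delta\}\le C\delta^m.\tag{5.1}$$
Second, let $K\subset K^*$ be bodies, and let $z\in K^*$ satisfy $z\cdot\nu=h_K(\nu)+\ell$ with $\ell>0$. If $K$ has width at most $w$ in the direction $\nu$, then
$$(1-t)z+tK\subset K^*\setminus\operatorname{int}K\qquad\text{for }0\le t\le\ell/(\ell+w).\tag{5.2}$$

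The next proposition contains Theorem 1(c).

**Proposition 5.1.** *After a rotation, $D=\Omega\times\mathbb R^m$ with $\Omega\subset\mathbb R^k$ bounded. Define $R=R(\tau)$ by $|\Omega|\,|B_R|=\tau$, put $\gamma=1/(2d)$, and write $\nu=(\nu_y,\nu_x)$. For every $\epsilon\in(0,1)$ and all large $\tau$, we have $K_\tau\subset\overline\Omega\times B_{(1+\epsilon)R}$ and*
$$\big|h(\nu,\tau)-h_\Omega(\nu_y)-R|\nu_x|\big|\le\epsilon R|\nu_x|+C\tau^{-\gamma}.\tag{5.3}$$
*Moreover,*
$$|(\Omega\times B_{(1-\epsilon)R})\setminus K_\tau|\to0\qquad(\tau\to\infty).\tag{5.4}$$

It will be essential that the volume in (5.4) is $o(1)$, and not merely $o(\tau)$.

*Proof.* If $k=0$, every sequence is admissible and the claims follow from Proposition 4.2. Assume $k\ge1$.

*Step 1: the gap persists.* Along admissible sequences, Proposition 4.2 gives $r(\Lambda\tau_i)/r(\tau_i)\to\Lambda^{1/m}$. By (4.3) and (4.4), $\limsup a_k(\Lambda\tau_i)/a_k(\tau_i)\le C_0$, with $C_0$ independent of $\Lambda\ge1$.

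Fix $\Lambda$ with $C_0\Lambda^{-1/m}<\frac12$. Then $\chi(\Lambda\tau)\le\chi(\tau)/2$ whenever $\tau$ is large enough and $\chi(\tau)$ is small enough. Iterating and using (4.3), we get $\chi(\tau)\to0$.

So every sequence is admissible, and $r(2\tau)/r(\tau)\to2^{1/m}$. With (4.4) and the lower bound on $a_1$ from (4.3), this gives
$$r=\tau^{1/m+o(1)},\qquad a_k=\tau^{o(1)}.$$

*Step 2: the central part barely moves.* Fix a small $\epsilon>0$. Let $L=L_\tau$ be the span of the $m$ longest axes. Then $K_\tau$ lies within distance $Ca_k$ of $L$. For large $\tau$, its projection to $L$ contains the centred ball of radius $(1-\epsilon/2)r$.

If $\nu$ is a normal at $z\in\partial K_\tau$ and $|z|\le(1-\epsilon)r$, then
$$(1-\epsilon/2)r|\nu_L|-Ca_k\le z\cdot\nu\le(1-\epsilon)r|\nu_L|+Ca_k.$$
Hence $|\nu_L|\le C_\epsilon a_k/r$, and the width of $K_\tau$ in the direction $\nu$ is at most $w=C'_\epsilon a_k$. By (2.1) and (5.1),
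$$|(K_{2\tau}\setminus K_\tau)\cap\{|z|\le(1-\epsilon)r(\tau)\}|\le\tau^{o(1)}.$$

Let $z\in K_{2\tau}$ satisfy $|z|\le(1-2\epsilon)r(\tau)$ and have distance $\ell>0$ from $K_\tau$. Its nearest point in $K_\tau$ has norm at most $|z|$, because $0\in K_\tau$. Apply (5.2) with the normal pointing from that point to $z$, and with $t=\min\{\epsilon,\ell/(\ell+w)\}$. The resulting copy of $K_\tau$ lies in $\{|z|\le(1-\epsilon)r\}$, so $t^d\tau\le\tau^{o(1)}$. Thus $\ell\le\tau^{-\gamma}$ for large $\tau$.

Any point of $D$ lies in some $K_{2^J\tau}$. Projecting it successively onto $K_{2^{J-1}\tau},\dots,K_\tau$ and summing, we obtain
$$\operatorname{dist}(z,K_\tau)\le C\tau^{-\gamma}\qquad\text{for }z\in\overline D,\ |z|\le(1-2\epsilon)r(\tau).\tag{5.5}$$

*Step 3: splitting.* Along a sequence, $K_{\tau_i}/r(\tau_i)$ converges to the unit ball of an $m$-dimensional subspace. This subspace lies in the recession cone of $\overline D$. Conversely, if $v$ is a unit recession direction, then (5.5) with $z=r(\tau_i)v/2$ shows that $v$ lies in the subspace. So the recession cone equals this subspace, and $D=\Omega\times\mathbb R^m$ with $\Omega$ bounded.

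*Step 4: asymptotics.* We have $K_\tau\subset\overline\Omega\times B_r$. For large $\tau$, (5.5) gives
$$h(\nu,\tau)\ge h_\Omega(\nu_y)+(1-3\epsilon)r|\nu_x|-C\tau^{-\gamma}.$$
So for $s\ge\tau$, any normal at a point of $\partial K_s$ with $|x|\le(1-4\epsilon)r(\tau)$ satisfies $\epsilon r(s)|\nu_x|\le Cs^{-\gamma}$. By (2.1) and (5.1),
$$|(\Omega\times B_{(1-4\epsilon)r(\tau)})\setminus K_\tau|\le C_\epsilon\int_\tau^\infty s^{-m\gamma}r(s)^{-m}\,ds\to0.$$
Since $|K_\tau|=\tau$ and $\epsilon$ is arbitrary, $r/R\to1$. All the assertions follow. ∎

## 6. A stability estimate for Minkowski's inequality

For compact bodies $A,A'$ of equal volume, define
$$\Delta(A,A')=\int(h_A-h_{A'})\,(dS_{A'}-dS_A)=d\,\big(V(A[n],A')+V(A'[n],A)-2|A|\big).$$
Minkowski's inequality says that $\Delta\ge0$, with equality exactly when $A$ and $A'$ are translates.

We need two simple bounds. If $A,Y\subset Z$ are compact bodies, then
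$$\int_{\{h_A>h_Y\}}(h_Z-h_Y)\,dS_A\le d\,|Z\setminus Y|.\tag{6.1}$$
Indeed, let $\hat A=\operatorname{conv}(A\cup Y)$. On the open set $\{h_A>h_Y\}$ we have $S_A=S_{\hat A}$. So the integral is at most $d\,(V(\hat A[n],Z)-V(\hat A[n],Y))$, and $Y\subset\hat A\subset Z$ gives (6.1).

Next, if $A\subset\mathbb R^k\times B_\varrho$ and $E\subset\mathbb R^k$ is Borel, the coarea formula for the projection to $\mathbb R^k$ gives
$$\int_{\partial A\cap\{y\in E\}}|\nu_x|\,d\mathcal H^n\le C\varrho^{m-1}|E|.\tag{6.2}$$

**Lemma 6.1.** *Given $m$ and $\Omega$, there are $\epsilon_0,C>0$ with the following property. Let $\epsilon\le\epsilon_0$, and let $\Omega'\subset\overline\Omega$ be compact and convex with $\eta:=|\Omega\setminus\Omega'|\le\epsilon_0$. Let $A,A'$ be bodies with*
$$\Omega'\times B_{1-\epsilon}\subset A,A'\subset\overline\Omega\times B_{1+\epsilon},\qquad|A|=|A'|,\qquad\int_Ax=\int_{A'}x.$$
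*For $(y,\theta)\in\Omega'\times S^{m-1}$, let $\rho(y,\theta)$ and $\rho'(y,\theta)$ be the radial functions of their slices over $y$. Put $\psi=\rho-\rho'$. Then*
$$\Delta(A,A')\ge\big(m+\tfrac12\big)\|\psi\|^2-C\eta,\qquad\|\psi\|^2=\int_{\Omega'\times S^{m-1}}\psi^2\,dy\,d\theta,$$
*where $d\theta$ is unnormalized surface measure.*

*Proof.* We average the Prékopa–Leindler inequality over exponential weights.

*Choice of weight.* For $\beta>0$, consider the operator $\mathsf T\varphi(\xi)=\int e^{\beta\xi\cdot\theta}\varphi(\theta)\,d\sigma(\theta)$ on $S^{m-1}$. Let $t_l$ be its eigenvalue on spherical harmonics of degree $l$.

For $m\ge2$, the Funk–Hecke formula gives $t_l=c_{m,\beta}I_{l+m/2-1}(\beta)$, where $I_\alpha$ is the modified Bessel function. So $t_l$ is positive and decreasing in $l$. The standard expansion of $I_\alpha$ gives, for fixed $l$,
$$t_l/t_0=1-\frac{l(l+m-2)}{2\beta}+O(\beta^{-2}).$$
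Hence $\beta(t_1^2-t_2^2)/(t_0t_1)\to m+1$ as $\beta\to\infty$. For $m=1$ put $t_2=0$; the same expression is then $\beta\tanh\beta$. In either case we can fix $\beta$ with
$$\frac{\beta\,(t_1^2-t_2^2)}{t_0t_1}>m+\frac12.\tag{6.3}$$
All constants below depend only on $m$, $\Omega$ and this $\beta$.

Put $w(|x|)=\int e^{\beta\xi\cdot x}d\sigma(\xi)$. Then $w$ is increasing, $w(1)=t_0$ and $w'(1)=\beta t_1$. The equation $(r^{m-1}w')'=\beta^2r^{m-1}w$ gives $\int_0^1w\,r^{m-1}dr=t_1/\beta$.

*The weighted inequality.* Let $F_\xi(A)=\int_Ae^{\beta\xi\cdot x}$. By Prékopa–Leindler, $\log F_\xi((1-s)A+sA')$ is concave in $s$. By the first variation formula for measures with continuous density [KL, Lemma 2.7], the derivative of $F_\xi((1-s)A+sA')$ at $s=0$ is $\int_{\partial A}(h_{A'}-h_A)(\nu)\,e^{\beta\xi\cdot x}\,d\mathcal H^n$. This integral is therefore at least $F_\xi(A)\log(F_\xi(A')/F_\xi(A))$.

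Add the same inequality with $A$ and $A'$ exchanged, and average over $\xi$. With $J(r)=w(1+\epsilon)-w(r)$, which is nonnegative on $[0,1+\epsilon]$, we obtain
$$w(1+\epsilon)\,\Delta(A,A')\ge\mathrm I-\mathrm{II},\tag{6.4}$$
where
$$\mathrm I=\int_{\partial A}(h_{A'}-h_A)J(|x|)\,d\mathcal H^n+\int_{\partial A'}(h_A-h_{A'})J(|x|)\,d\mathcal H^n,$$
$$\mathrm{II}=\int\frac{(F_\xi(A)-F_\xi(A'))^2}{\min\{F_\xi(A),F_\xi(A')\}}\,d\sigma(\xi).$$

*The term $\mathrm I$.* Let $Y=\Omega'\times B_2$ and $Z=\overline\Omega\times B_2$. Since $h_{A'}\ge h_Y-2|\nu_x|$, we have
$$(h_A-h_{A'})_+\le(h_A-h_Y)_++2|\nu_x|.$$
By (6.1) and (6.2), the part of $\partial A$ with $y\notin\operatorname{int}\Omega'$ contributes at least $-C\eta$ to $\mathrm I$. The same holds for $A'$.

At a point $(y,\rho\theta)\in\partial A$ with $y\in\operatorname{int}\Omega'$, we have
$$(h_A-h_{A'})(\nu)\le\psi\;\theta\cdot\nu_x,\qquad\theta\cdot\nu_x\,d\mathcal H^n=\rho^{m-1}dy\,d\theta.\tag{6.5}$$
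The inequality holds because $(y,\rho'\theta)\in A'$. The symmetric statements hold on $\partial A'$. On $[1-\epsilon,1+\epsilon]$, the derivative of $J(r)r^{m-1}$ is $-\beta t_1+O(\epsilon)$. Therefore
$$\mathrm I\ge-\int\psi\,\big(J(\rho)\rho^{m-1}-J(\rho')\rho'^{\,m-1}\big)\,dy\,d\theta-C\eta\ge(\beta t_1-C\epsilon)\|\psi\|^2-C\eta.$$

*The term $\mathrm{II}$.* Let $\bar\psi(\theta)$ be the mean of $\psi(\cdot,\theta)$ over $\Omega'$, and let $\mu=|\Omega'||S^{m-1}|$. Then $\mu\int\bar\psi^2d\sigma\le\|\psi\|^2$. For any $C^1$ function $f(x)$, polar coordinates give
$$\int_Af-\int_{A'}f=\mu\int\bar\psi f\,d\sigma+O(\epsilon\|\psi\|+\eta)\,\|f\|_{C^1(B_2)}.$$
Taking $f=1$ and $f=x_j$ shows that the components of $\bar\psi$ of degrees $0$ and $1$ are $O(\epsilon\|\psi\|+\eta)$. On the remaining degrees, $\mathsf T$ has norm $t_2$. Taking $f=e^{\beta\xi\cdot x}$ then gives
$$\int(F_\xi(A)-F_\xi(A'))^2\,d\sigma(\xi)\le(\mu t_2^2+C\epsilon)\|\psi\|^2+C\eta.$$
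Both $F_\xi(A)$ and $F_\xi(A')$ are at least $\mu t_1/\beta-C\epsilon$. Hence
$$\mathrm{II}\le(\beta t_2^2/t_1+C\epsilon)\|\psi\|^2+C\eta.$$

Inserting both bounds into (6.4) and using (6.3) proves the lemma. ∎

## 7. Uniqueness

Let $K_\tau,K'_\tau$ be compact ancient flows, with support functions $h,h'$ and area measures $S,S'$. Put $\Delta(\tau)=\Delta(K_\tau,K'_\tau)$. By (4.1), this function is locally Lipschitz.

**Lemma 7.1.** *For a.e. $\tau$,*
$$\dot\Delta\ge\int\frac{(\dot h-\dot h')^2}{\dot h\,\dot h'}\,d\sigma.$$

*Proof.* By concavity, the forward difference quotients of $h$ and $h'$ are continuous functions that increase to $\dot h$ and $\dot h'$ as the step decreases. Multilinearity, weak continuity of mixed area measures, and monotone convergence therefore give
$$d\,\frac{\mathrm d}{\mathrm d\tau}V(K_\tau[n],K'_\tau)\ge\int\dot h'\,dS+n\int\dot h\,dS(K_\tau[n-1],K'_\tau).$$
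By (4.2), the absolutely continuous parts of $S$ and $S'$ have densities $1/\dot h$ and $1/\dot h'$ with respect to $\sigma$. The absolutely continuous part of a mixed area measure is given by the mixed discriminant of the a.e. Hessians of the support functions. By the mixed discriminant inequality, its density here is at least $\dot h^{-(n-1)/n}\,\dot h'^{\,-1/n}$.

With $\zeta=\dot h'/\dot h$, the right side is thus at least $\int(\zeta+n\zeta^{-1/n})\,d\sigma$. Adding the symmetric inequality gives
$$\dot\Delta\ge\int\big(\zeta+\zeta^{-1}+n(\zeta^{1/n}+\zeta^{-1/n})-2d\big)\,d\sigma\ge\int(\zeta+\zeta^{-1}-2)\,d\sigma.\qquad∎$$

The next lemma controls the directions in which the equation degenerates, including the normals of flat sides.

**Lemma 7.2.** *Suppose (4.2) holds at $\tau$. Let $Z\supset K_\tau$ be a compact body and $\Lambda>1$. For every Borel set $E\subset S^n$,*
$$\int_E(h_Z-h)\,dS\le2\Lambda\tau\,\sigma(E)+2^dd\,|Z\setminus K_{\Lambda\tau}|.$$

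*Proof.* Put $Y=Z\cap K_{\Lambda\tau}$ and $M=\frac12(K_\tau+Z)$. Where $h_M\le h_Y$, concavity in time gives
$$h_Z-h=2(h_M-h)\le2(h_Y-h)\le2\Lambda\tau\,\dot h.$$
By (4.2), this part of $E$ contributes at most $2\Lambda\tau\sigma(E)$.

Where $h_M>h_Y$, we have $h_Z-h=2(h_Z-h_M)\le2(h_Z-h_Y)$. Since $S\le2^nS_M$, inequality (6.1) bounds this contribution by $2^dd\,|Z\setminus Y|$. ∎

**Proof of uniqueness in Theorem 1(d).** Suppose both flows sweep out $\Omega\times\mathbb R^m$. Proposition 5.1 applies to both with the same $R$, and its conclusions do not depend on the choice of origin. For large $\tau$, both slices lie in $Z=\overline\Omega\times B_{2R}$. Hence
$$\Delta(\tau)\le C\tau.\tag{7.1}$$

Fix $\epsilon\le\epsilon_0$ so small that
$$q:=\frac{m(1+\epsilon)^m}{m+\frac12}<1.$$
Consider a large $\tau$ at which (4.2) holds for both flows and Lemma 7.1 holds. Below, $o(1)$ refers to $\tau\to\infty$.

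*Step 1: normalization.* By Proposition 5.1, the $x$-components of both centroids are $o(R)$. For this $\tau$, translate the second flow along $\mathbb R^m$ by $o(R)$ so that they agree. This does not change $\Delta$, $S'$ or $\dot h'$. It also preserves the asymptotics of Proposition 5.1 at times comparable to $\tau$.

Let
$$\Omega'=\{y:\ \{y\}\times B_{(1-\epsilon)R}\subset K_\tau\cap K'_\tau\},\qquad\eta=|\Omega\setminus\Omega'|.$$
For $y\in\Omega\setminus\Omega'$, one of the two slices over $y$ misses a cap of $B_{(1-\epsilon/2)R}$ of volume $c_\epsilon R^m$. So (5.4) gives $R^m\eta=o(1)$.

Apply Lemma 6.1 to the images of $K_\tau,K'_\tau$ under $(y,x)\mapsto(y,x/R)$. Mixed volumes scale by the determinant, so
$$\big(m+\tfrac12\big)R^m\|\psi\|^2\le\Delta+o(1).\tag{7.2}$$

*Step 2: the degenerate directions.* Put $\phi=h-h'$ and $G=\{\nu:R|\nu_x|\ge\tau^{-\gamma/2}\}$. By (5.1), $\tau\,\sigma(G^c)=o(1)$. Lemma 7.2 with $\Lambda=4^m$, together with (5.4), gives
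$$\int_{G^c}\phi\,(dS'-dS)\le\int_{G^c}(h_Z-h')\,dS'+\int_{G^c}(h_Z-h)\,dS=o(1).$$

*Step 3: the speed on $G$.* By (5.3), uniformly for $\nu\in G$ and $\lambda\in[\frac12,2]$,
$$\frac{h(\nu,\lambda\tau)-h_\Omega(\nu_y)}{R|\nu_x|}=\lambda^{1/m}+o(1).$$
The left side is concave in $\lambda$, so its one-sided derivatives at $\lambda=1$ converge to $1/m$. The same holds for $h'$. Thus, uniformly on $G$,
$$\dot h,\ \dot h'=(1+o(1))\frac{R|\nu_x|}{m\tau},\qquad|\phi|\le R|\nu_x|.\tag{7.3}$$
In particular $dS=d\sigma/\dot h$ and $dS'=d\sigma/\dot h'$ on $G$. Step 2, Cauchy–Schwarz and Lemma 7.1 now give
$$\Delta\le o(1)+\int_G\phi\,\frac{\dot h-\dot h'}{\dot h\dot h'}\,d\sigma\le o(1)+\big(N\dot\Delta\big)^{1/2},\tag{7.4}$$
where
$$N=\int_G\frac{\phi^2}{\dot h\dot h'}\,d\sigma=\int_G\frac{\phi_+^2}{\dot h'}\,dS+\int_G\frac{\phi_-^2}{\dot h}\,dS'.$$

*Step 4: the bound for $N$.* Write the first term of $N$ as an integral over $\partial K_\tau$. Over $\operatorname{int}\Omega'$, the unscaled form of (6.5) and the bounds $0\le\theta\cdot\nu_x\le|\nu_x|$ give
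$$\frac{\phi_+^2}{|\nu_x|}\,d\mathcal H^n\le R^2\psi_+^2\;\theta\cdot\nu_x\,d\mathcal H^n\le(1+\epsilon)^{m-1}R^{m+1}\psi_+^2\,dy\,d\theta.$$
At the remaining points with normal in $G$, we have $\phi_+^2/|\nu_x|\le R^2|\nu_x|$. By (6.2), the integral of this over those points is at most $CR^{m+1}\eta$.

The second term is treated in the same way on $\partial K'_\tau$, with $\psi_-$ in place of $\psi_+$. Using (7.3) and then (7.2), we get for large $\tau$
$$N\le m\tau R^m\big((1+\epsilon)^m\|\psi\|^2+C\eta\big)\le\tau\,(q\Delta+o(1)).\tag{7.5}$$

*Step 5: conclusion.* Suppose $\Delta$ is positive at some time. By Lemma 7.1 it is then bounded below by a positive constant for all larger $\tau$. So (7.4) and (7.5) give
$$\tau\dot\Delta\ge\big(q^{-1}-o(1)\big)\,\Delta$$
for a.e. large $\tau$. Since $q<1$, this contradicts (7.1).

Hence $\Delta\equiv0$. For the original flows, the equality case of Minkowski's inequality gives $K'_\tau=K_\tau+v(\tau)$. Lemma 7.1 gives $\dot h=\dot h'$ a.e., so $v$ is constant. Since the swept regions coincide, $v\in\{0\}\times\mathbb R^m$. ∎

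## 8. Existence

For $k=0$, take the shrinking sphere. Let $k\ge1$ and $w=\operatorname{diam}\Omega$, and define $R(\tau)$ by $|\Omega||B_R|=\tau$.

For $J\in\mathbb N$, let $K_\tau$, $0<\tau\le2^J$, be the flow starting from $\overline\Omega\times B_{R(2^J)}$, indexed by volume. It is $O(m)$-invariant by Lemma 2.2. So its projection $\Omega_\tau$ to $\mathbb R^k$ equals its slice at $x=0$. Put $r=\max_{K_\tau}|x|$. Then $r\ge R(\tau)$, and $K_\tau\supset\{y_0\}\times B_r$ for some $y_0$. The constants below do not depend on $J$.

Let $s\ge\tau$, and let $\nu$ be a normal at $(y,x)\in\partial K_s$ with $|x|\le r/2$. Then
$$y_0\cdot\nu_y+r|\nu_x|\le y\cdot\nu_y+\tfrac r2|\nu_x|,$$
so $|\nu_x|\le2w/R(\tau)$. By (2.1) and (5.1), for $2\tau\le2^J$,
$$|(K_{2\tau}\setminus K_\tau)\cap\{|x|\le r/2\}|\le C\tau R(\tau)^{-m}\le C.$$

Let $y\in\Omega_{2\tau}$ have distance $\ell>0$ from $\Omega_\tau$. Apply (5.2) with $z=(y,0)$ and $t=\ell/(2w)\le\frac12$. It gives $t^d\tau\le C$, so $\ell\le C\tau^{-1/d}$. Summing over dyadic times,
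$$\operatorname{dist}_{\mathcal H}(\Omega_\tau,\overline\Omega)\le C\tau^{-1/d}\qquad(\tau=2^j\le2^J).\tag{8.1}$$

For large dyadic $\tau$, the volume of $\Omega_\tau$ is therefore bounded below. Since $K_\tau\supset\frac12(\Omega_\tau+y_0)\times B_{r/2}$, we get $r^m\le C\tau$. So the slices at each fixed $\tau$ are bounded uniformly in $J$.

As $J\to\infty$, a subsequence converges to a compact $O(m)$-invariant ancient flow in $\overline\Omega\times\mathbb R^m$. By (8.1) and $r\ge R(\tau)$, its swept region is $\Omega\times\mathbb R^m$. This completes the proof of Theorem 1. ∎

## 9. Proof of Corollary 2

By Theorem 1, it remains to exclude a smooth compact solution of positive curvature with $k\ge1$ and $m\ge2$. Suppose there is one.

Centre a largest ball of $\overline\Omega$ at the origin, and let $\rho_0$ be its radius. For $\rho\in[\rho_0/2,\rho_0)$ and $a=R(\tau)/4$, define
$$b=b_0+a|\nu_x|,\qquad b_0=\big(\rho^2|\nu_y|^2+a^2|\nu_x|^2\big)^{1/2}.$$
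By (5.3), there is $\tau_0$ independent of $\rho$ such that
$$h-b\ge(\rho_0-\rho)|\nu_y|+a|\nu_x|-C\tau^{-\gamma}\qquad(\tau\ge\tau_0).$$
So $h>b$ for all sufficiently large $\tau$.

Suppose there is a largest $\tau\ge\tau_0$ at which $h=b$ for some $\nu$. If $\tau_0$ is large, then at this point $a|\nu_x|\le1$, so $\nu_y\ne0$ and $b_0\le\rho_0+1$. Also $\nu_x\ne0$, since a smooth function cannot touch $b$ from above at a conical singularity.

At the contact point $\dot h\ge\dot b\ge\dot a|\nu_x|$, and the product of the principal radii of $h$ is at least that of $b$. The principal radii of $b$ are:

- $\rho^2/b_0$, with multiplicity $k-1$;
- $\rho^2a^2/b_0^3$, with multiplicity one;
- $a^2/b_0+a/|\nu_x|$, with multiplicity $m-1$.

The flow equation therefore gives
$$\frac1{|S^n|}\ge\dot a\,a^{m-1}\,|\nu_x|^{2-m}\,\frac{\rho^{2k}a^2}{b_0^{k+2}}\ge c\,a^2,$$
because $\dot a\,a^{m-1}$ is a positive constant and $m\ge2$. This is impossible if $\tau_0$ is large, independently of $\rho$.

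Hence $h\ge b$ for $\tau\ge\tau_0$. Letting $\rho\uparrow\rho_0$, we get $K_\tau\supset\{|y|\le\rho_0\}\times B_{R/4}$. Choose $y_1\in\partial\Omega$ with $|y_1|=\rho_0$. Then $\partial K_\tau$ contains the disc $\{y_1\}\times B_{R/4}$, which contradicts positive curvature. ∎
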